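# Selmer groups of elliptic curves ordered by conductor

Claude

*Autonomous unpublished manuscript*

**Abstract.** For κ > 1, we consider the elliptic curves over ℚ whose height is at most the κ-th power of their conductor. When curves are ordered by conductor, this family is conjectured to have density one. We prove unconditionally that the average size of its 2-Selmer groups is 3 for every κ ≤ 4/3, and that its average rank is at most 1.05. For κ sufficiently close to 1, we prove that the 3-, 4- and 5-Selmer groups have average sizes 4, 7 and 6. The main input is a Selmer-weighted tail estimate of the expected order.

## 1. Introduction

An elliptic curve $E/\mathbb Q$ has a unique model $E_{AB}:y^2=x^3+Ax+B$ with $A,B\in\mathbb Z$ and $p^6\nmid B$ whenever $p^4\mid A$. We write $\Delta=4A^3+27B^2$ and $H(E)=\max\{4|A|^3,27B^2\}$, and we denote the conductor by $C(E)$. Bhargava and Shankar [1, 2, 3, 4] proved that when curves are ordered by $H$, the average size of $\mathrm{Sel}_n(E)$ is the divisor sum $\sigma(n)$ for $n=2,3,4,5$.

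The same averages are expected when curves are ordered by conductor. In that ordering even the number of curves is hard to control. Watkins [13] conjectured that there are $\sim cX^{5/6}$ curves of conductor at most $X$, and Duke and Kowalski [6] proved the upper bound $O(X^{1+\epsilon})$. The obstacle is that $4A^3$ may be very close to $-27B^2$, at the real place or at finite places.

Shankar, Shankar and Wang [10] studied curves with small $j$-invariant and good reduction at 2 and 3. They counted by conductor two subfamilies: $\mathcal E_{\rm sf}$, where $\Delta_{\min}/C$ is squarefree, and $\mathcal E_\kappa$, where $|\Delta_{\min}|<C^\kappa$ with $\kappa<7/4$. They proved that the 2-Selmer average is 3 in $\mathcal E_{\rm sf}$, which is expected to omit a positive proportion of such curves. They left open the Selmer average in $\mathcal E_\kappa$, which is expected to omit almost none. Xiao [14] studied curves with a rational 2-torsion point, and Chan and Koymans [5] made progress at the real place.

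Recently Jeong, Oh and Park [9] deduced Watkins' conjecture from Vojta's conjecture. As they report, a proof of the latter has been announced by OpenAI. We use neither that announcement nor any conjecture.

For $\kappa>1$, define
$$\mathcal F_\kappa=\{E/\mathbb Q: H(E)\le C(E)^\kappa\}.$$
There is no condition at 2 or 3, and the $j$-invariant may be as large as a power of the conductor.

**Theorem 1.1.** *Let $1<\kappa\le 4/3$. When the curves in $\mathcal F_\kappa$ are ordered by conductor, the average size of their 2-Selmer groups is 3.*

**Theorem 1.2.** *There is a constant $\kappa_0>1$ with the following property. If $1<\kappa\le\kappa_0$ and $n\in\{3,4,5\}$, then the average size of $\mathrm{Sel}_n(E)$ over $\mathcal F_\kappa$, ordered by conductor, is $\sigma(n)$.*

**Corollary 1.3.** *Let $1<\kappa\le4/3$. When the curves in $\mathcal F_\kappa$ are ordered by conductor, the limit superior of their average rank is at most $1.05$.*

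Finitely many congruence conditions may be added, and the 2-Selmer average in $\mathcal E_\kappa$ is also 3 for $\kappa<4/3$; see §5. Watkins' conjecture, with its predicted constant, is equivalent to $\mathcal F_\kappa$ having density one.

These results fall short of the conjecture for all elliptic curves: we prove nothing about curves with $H>C^{4/3}$. The exponent $4/3$ is also smaller than the exponent $7/4$ reached in [10] for the count without Selmer weights.

The theorems follow from a uniformity estimate. Put
$$\mathcal T(X,Q)=\{E: X<C(E)\le 2X,\ \ QX<H(E)\le 2QX\}.$$

**Theorem 1.4.** *There are positive constants $\theta_n$, with $\theta_2=1/3$, such that for $n\in\{2,3,4,5\}$, $X\ge1$ and $1\le Q\le 4X^{\theta_n}$ we have*
$$\sum_{E\in\mathcal T(X,Q)}|\mathrm{Sel}_n(E)|\ll_\epsilon X^{5/6}Q^{-1/6+\epsilon}.$$

The exponent $-1/6$ is the expected one. It occurs in [10, Theorem 1.4] for $\mathcal E_{\rm sf}$, and in the conditional unweighted bound [9, Proposition 3.2]. Our loss is $Q^\epsilon$ rather than $X^\epsilon$. This lets us deduce the main theorems from the results of [1, 2, 3, 4] without needing error terms in them.

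We now describe the proof. The Selmer estimate of [10] averages over the square factors of the discriminant. Higher powers are too sparse for this, so we work with one modulus at a time. We first pass to Selmer elements that are locally trivial at infinity and at the primes dividing the modulus. This standard device costs only $Q^\epsilon$, and it makes the local shape of a Selmer element that of the Weierstrass equation.

For $n=2$, we must then count binary quartic forms in lattices whose covolume is large compared with the size of the forms. Each such lattice contains all products of two elements from a lattice of binary quadratic forms. A quartic whose Galois group contains $A_4$ avoids the subspaces spanned by the shortest of these products. So if the lattice contains even one such quartic of the relevant size, four of its five successive minima are small. We control the fifth on average.

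The averaging over a fundamental domain is that of [1], and the local analysis adapts [10, §2]. Lattices of binary quadratic forms were used by Elkies [7] to count small values of $x^3-y^2$. Other uniformity estimates for binary quartic forms appear in the work of Shankar and Taniguchi [11].

In §2 we attach lattices to reduction types. In §3 we count quartic forms in these lattices. Theorem 1.4 is proved in §4, and the main results in §5.

## 2. Reduction types and lattices

Let $\phi(x)=x^3+Ax+B$. For a prime $p\ge5$, put $j=v_p(\Delta)-v_p(C(E))$. Then $j=0$ exactly when the Kodaira symbol is $\mathrm I_0$, $\mathrm I_1$ or II. To each remaining symbol we attach the following exponents.

| Symbol | $j$ | $(\alpha,\beta,\gamma)$ | $\rho$ | $(\delta_0,\delta_1,\delta_2)$ |
|---|---|---|---|---|
| $\mathrm I_k$, $k\ge2$ | $k-1$ | $(k,\lceil k/2\rceil,0)$ | $\lceil k/2\rceil$ | $(\lceil k/2\rceil,0,0)$ |
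| $\mathrm{III}$ | 1 | $(2,1,0)$ | 1 | $(1,0,0)$ |
| $\mathrm{IV}$ | 2 | $(2,1,1)$ | 1 | $(1,1,0)$ |
| $\mathrm I_k^*$, $k\ge0$ | $k+4$ | $(k+3,\lceil k/2\rceil+2,1)$ | $\lceil k/2\rceil+1$ | $(\lfloor k/2\rfloor+2,1,1)$ |
| $\mathrm{IV}^*$ | 6 | $(4,3,2)$ | 2 | $(2,1,1)$ |
| $\mathrm{III}^*$ | 7 | $(5,3,2)$ | 2 | $(3,1,1)$ |
| $\mathrm{II}^*$ | 8 | $(5,4,2)$ | 2 | $(3,1,1)$ |

*Table 1.*

For $p\in\{2,3\}$, put $k=v_p(\Delta)-14$. If $k\ge2$ we assign to $p$ the row $\mathrm I_k$, whatever the Kodaira symbol is. Otherwise we assign no row.

The *type* $\Sigma$ of $E$ is the finite set of primes that have been assigned a row, together with these rows. Define
$$m=\prod_{p\in\Sigma}p^{j},\qquad q=\prod_{p\in\Sigma}p^{j+1}=m\,\mathrm{rad}(m).$$
The conductor exponents at 2 and 3 are bounded, so
$$|\Delta|\asymp m\,C(E).\tag{1}$$
At most $3^{\omega(m)}$ types have a given value of $m$.

**Lemma 2.1.** *Let $E_{AB}$ have type $\Sigma$, and let $p\in\Sigma$.*

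*(a) There is $x_0\in\mathbb Z_p$ such that $\phi(x+x_0)=x^3+a_2x^2+a_1x+a_0$ with $p^\alpha\mid a_0$, $p^\beta\mid a_1$ and $p^\gamma\mid a_2$.*

*(b) We have $p^{j+1-\alpha}\mid A$. The class of $A$ modulo $p^\alpha$ confines $B$ to $O(1)$ classes modulo $p^\alpha$.*

**Proof.** When $A\neq0$, the number $x_0=-3B/(2A)$ satisfies
$$\phi(x_0)=-\frac{B\Delta}{8A^3},\qquad \phi'(x_0)=\frac{\Delta}{4A^2}.\tag{2}$$

First let $p\ge5$. We read the valuations of $A$ and $B$ from Tate's algorithm [12, IV.9].

For $\mathrm I_k$, both $A$ and $B$ are units and $v_p(\Delta)=k$. For $\mathrm I_k^*$ with $k\ge1$, the valuations of $A,B,\Delta$ are $2,3,k+6$. In these cases (a) follows from (2). Part (b) holds because a unit has at most two square roots modulo $p^k$.

For $\mathrm{III},\mathrm{IV},\mathrm I_0^*,\mathrm{IV}^*,\mathrm{III}^*,\mathrm{II}^*$, the pair $(v_p(A),v_p(B))$ is at least $(1,2)$, $(2,2)$, $(2,3)$, $(3,4)$, $(3,5)$, $(4,5)$ respectively. Both claims follow, with $x_0=0$.

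Now let $p\le3$. One of $v_p(4A^3)$ and $v_p(27B^2)$ is at most 13. Since $v_p(\Delta)>13$, the two are equal. By (2), both $\phi(x_0)$ and $\phi'(x_0)$ are divisible by $p^k$. Since $\phi$ is monic, $x_0\in\mathbb Z_p$. Finally, the congruence $27B^2\equiv-4A^3\pmod{p^k}$ has $O(1)$ solutions $B$ of bounded valuation. ∎

Write binary quartic and quadratic forms as $f=\sum a_ix^iy^{4-i}$ and $h=\sum h_ix^iy^{2-i}$. Denote the spaces of such forms by $V_4$ and $V_2$. Given $\Sigma$, define
$$L=\{f\in V_4(\mathbb Z):p^\alpha\mid a_0,\ p^\beta\mid a_1,\ p^\gamma\mid a_2\text{ for all }p\in\Sigma\},$$
$$M=\{h\in V_2(\mathbb Z):p^{\delta_i}\mid h_i\text{ for all }p\in\Sigma\text{ and }0\le i\le 2\}.$$
Put $N=\prod_{p\in\Sigma}p^\rho$. The group $\mathrm{SL}_2$ acts on forms by $(g\cdot f)(x,y)=f((x,y)g)$.

**Lemma 2.2.** *The lattices $L$ and $M$ are stable under $\Gamma_0(N)$, and the product of any two elements of $M$ lies in $L$. Moreover,*
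$$[V_4(\mathbb Z):L]=Nq,\qquad N\le[V_2(\mathbb Z):M]\le m.$$

**Proof.** In every row of Table 1, the sequences $(\alpha,\beta,\gamma,0,0)$ and $(\delta_0,\delta_1,\delta_2)$ are nonincreasing, with consecutive differences at most $\rho$. This gives stability. Every row also satisfies
$$2\delta_0\ge\alpha,\qquad \delta_0+\delta_1\ge\beta,\qquad\min\{\delta_0+\delta_2,2\delta_1\}\ge\gamma,$$
which gives the claim on products. The index statements follow from $\alpha+\beta+\gamma=\rho+j+1$ and $\rho\le\delta_0+\delta_1+\delta_2\le j$. ∎

## 3. Binary quartic forms with an approximate double root

Fix a type $\Sigma$ and a real number $0<\eta\le1$. The real counterparts of $L$ and $M$ are the norms
$$\|f\|=\max\{\eta^{-1}|a_0|,\eta^{-1/2}|a_1|,|a_2|,|a_3|,|a_4|\},\qquad \|h\|=\max\{\eta^{-1/2}|h_0|,|h_1|,|h_2|\}.$$
They satisfy $\|hh'\|\le3\|h\|\|h'\|$. Put
$$W=\eta^{-1/2}[V_2(\mathbb Z):M].$$
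Call $f\in V_4(\mathbb Z)$ *generic* if its roots are distinct and its Galois group contains $A_4$.

**Theorem 3.1.** *Suppose $W\le R^{3/2}$. Let $\mathcal N$ be the number of $\mathrm{SL}_2(\mathbb Z)$-orbits containing a generic $f\in L$ such that $\|g\cdot f\|\le R$ for some $g\in\mathrm{SL}_2(\mathbb R)$. Then*
$$\mathcal N\ll_\epsilon W^\epsilon R^5\eta/q.$$

### 3.1. Averaging

Let $U\subset\mathrm{SL}_2(\mathbb R)$ consist of the matrices with all entries at most 2 and lower left entry at most $\eta^{1/2}$, in absolute value. Its Haar measure is $\gg\eta^{1/2}$. There is an absolute constant $c$ such that $\|u\cdot f\|\le c\|f\|$ for all $u\in U$ and all $f$. Define
$$n(g)=\#\{f\in L\text{ generic}:\|g\cdot f\|\le cR\}.$$

Let $f$ be a form as in Theorem 3.1. The set of $g$ with $\|g\cdot f\|\le cR$ contains a translate of $U$, and the stabilizer of $f$ has bounded order. Unfolding therefore gives
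$$\mathcal N\ll\eta^{-1/2}\int_{\mathrm{SL}_2(\mathbb R)/\Gamma_0(N)}n(g)\,dg.\tag{3}$$

### 3.2. Successive minima

Let $\mu_1(g)\le\mu_2(g)\le\mu_3(g)$ be the successive minima of $M$ for the norm $h\mapsto\|g\cdot h\|$.

**Lemma 3.2.** *If $W\le R^{3/2}$, then*
$$n(g)\ll\frac{R^5\eta^{3/2}}{Nq}\Bigl(1+\frac{W}{R\,\mu_1(g)}\Bigr).$$

**Proof.** Let $\lambda_1\le\dots\le\lambda_5$ be the successive minima of $L$ for $f\mapsto\|g\cdot f\|$. By Minkowski's second theorem,
$$\mu_1\mu_2\mu_3\asymp W,\qquad\lambda_1\cdots\lambda_5\asymp Nq\,\eta^{-3/2}.$$
Choose independent forms $P_1,P_2,P_3\in M$ attaining the $\mu_i$. Then $P_iP_j$ lies in $L$ and has norm at most $3\mu_i\mu_j$. We may assume $n(g)>0$, and we fix a generic $f$ counted by $n(g)$.

We first bound $\lambda_4$. Each of the triples
$$(P_1^2,P_1P_2,P_1P_3),\qquad(P_1^2,P_1P_2,P_2^2)$$
is linearly independent. A form in the rational span of the first is divisible by $P_1$. A form in the rational span of the second factors into two quadratics over a field of degree at most 2. Hence $f$ lies in neither span. Since
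$$\min\{\mu_1\mu_3,\mu_2^2\}\le(\mu_1\mu_2\mu_3)^{2/3}\ll R,$$
one of the triples, together with $f$, shows that $\lambda_4\ll R$.

Next we bound $\lambda_5$. The products $P_iP_j$ with $i\le2$ span $P_1V_2(\mathbb Q)+P_2V_2(\mathbb Q)$. If $P_1$ and $P_2$ are coprime, this is all of $V_4(\mathbb Q)$. Otherwise it is the hyperplane of multiples of their common linear factor, which does not contain $f$. In both cases
$$\lambda_5\ll R+\mu_2\mu_3\ll R+W/\mu_1.$$

The lemma now follows from the standard bound $n(g)\ll\prod_i\max\{1,R/\lambda_i\}$. ∎

### 3.3. The first minimum on average

**Lemma 3.3.** *We have*
$$\int_{\{g\in\mathrm{SL}_2(\mathbb R)/\Gamma_0(N)\,:\,n(g)>0\}}\frac{dg}{\mu_1(g)}\ll_\epsilon N\,W^{-1/3+\epsilon}\log 2R.$$

**Proof.** Write $g=kb\gamma$, where $k\in\mathrm{SO}_2$, the matrix $b$ lies in the triangular part of a Siegel set, and $\gamma\in\mathrm{SL}_2(\mathbb Z)/\Gamma_0(N)$. Let $\tau\gg1$ be the height of $b$ in the cusp; it carries the measure $\tau^{-2}d\tau$. Writing $|\cdot|$ for the largest absolute value of a coefficient, we have
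$$|b\cdot h|\asymp\max\{\tau|h_0|,|h_1|,\tau^{-1}|h_2|\},\qquad|b\cdot f|\gg\tau^2|a_0|.$$
A generic form has $a_0\ne0$, so $n(g)>0$ forces $\tau\ll R^{1/2}$.

Fix $b$, and choose $k$ and $\gamma$ uniformly at random. The index of $\Gamma_0(N)$ is $O(N^{1+\epsilon})$, and $N\le W$. So it suffices to show that
$$\mathbb E\,\mu_1^{-1}\ll\tau W^{-1/3+\epsilon}.\tag{4}$$

*Reduction to primitive forms.* For coprime $u,w$ with $u$ squarefree, put
$$M(u,w)=\{h\in V_2(\mathbb Z):uw\mid h_0,\ u\mid h_1\},\qquad W(u,w)=u^2w\,\eta^{-1/2}.$$
By Table 1 we have $M=t\,M(u,w)$ with $uw\mid N$. Here $t$ is the product of the primes with starred symbols, and $u$ is the product of those with symbol IV. Thus $W=t^3W(u,w)$.

Let $\mu^*(u,w)$ be the minimum of $\|g\cdot h\|$ over the forms $h\in M(u,w)$ with coprime coefficients. Dividing a form by its content gives
$$\mu_1^{-1}\le t^{-1}\sum_{e_1\mid u}\sum_{e_2\mid w}(e_1e_2)^{-1}\mu^*(u/e_1,w/e_2)^{-1}.$$
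We have $(e_1e_2)^{-1}W(u/e_1,w/e_2)^{-1/3}\le W(u,w)^{-1/3}$. Hence (4) will follow once we prove
$$\mathbb E\,\mu^*(u,w)^{-1}\ll\tau W_0^{-1/3+\epsilon},\qquad W_0=W(u,w),\tag{5}$$
for all such pairs with $uw\mid N$.

*The probability for one form.* Let $T\ll W_0^{1/3}$. If $\mu^*(u,w)\le T$, then some primitive $h\in V_2(\mathbb Z)$ satisfies
$$\gamma^{-1}\cdot h\in M(u,w)\quad\text{and}\quad\|kb\cdot h\|\le T.\tag{6}$$
For fixed $h$, these two events are independent. Let $d$ be the discriminant of $h$.

The first event requires $u\mid d$. It also requires that $h$ vanish at a uniformly random point of $\mathbb P^1(\mathbb Z/uw)$. For $p\mid u$ there is then just one root modulo $p$. Modulo a general prime power $p^s$, completing the square shows that there are $O(\gcd(p^s,d)^{1/2})$ roots. So the first event has probability
$$\ll w^\epsilon\,\mathbf 1_{u\mid d}\,\frac{\gcd(w,d)^{1/2}}{uw}.$$

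The second event requires
$$h_0\ll T/\tau,\qquad h_1\ll T,\qquad h_2\ll T\tau.\tag{7}$$
In particular $T\gg1/\tau$. It also requires $|(b\cdot h)(\xi)|\le T\eta^{1/2}$ at a uniformly random unit vector $\xi$. If $d\ne0$, diagonalizing $b\cdot h$ by a rotation shows that this has probability $\ll T\eta^{1/2}|d|^{-1/2}$. If $d=0$, then $h=\pm\ell^2$ with $\ell$ a primitive linear form, and the probability is $\ll T^{1/2}\eta^{1/4}/|b\cdot\ell|$.

Thus, up to a factor $O(w^\epsilon)$, the probability of (6) is at most
$$\frac{T}{W_0}\cdot\mathbf 1_{u\mid d}\,\frac{u\gcd(w,d)^{1/2}}{|d|^{1/2}}\quad(d\neq0),\qquad\quad\Bigl(\frac T{W_0}\Bigr)^{1/2}\frac1{|b\cdot\ell|}\quad(d=0).\tag{8}$$

*Summing over forms.* We sum (8) over the forms satisfying (7), omitting factors $W_0^\epsilon$. Note that $d\ne0$ forces $T\gg1$.

1. Suppose $d\neq0$ and $h_0h_2\ne0$. By the divisor bound, each $d$ arises from $O(T^{1+\epsilon})$ forms. Also
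$$\sum_{\substack{0<|d|\ll T^2\\u\mid d}}\frac{u\gcd(w,d)^{1/2}}{|d|^{1/2}}\ll\sum_{e\mid w}ue^{1/2}\cdot\frac{T}{ue}\ll w^\epsilon T.$$
These forms contribute $T^3/W_0$.

2. Suppose $d\ne0$ and $h_0h_2=0$. Then $d=h_1^2$ and $u\mid h_1$, and each $h_1$ arises from $O(T\tau)$ forms. The sum of $u\gcd(w,h_1)/|h_1|$ over these $h_1$ is $O(W_0^\epsilon)$. These forms contribute $T^2\tau/W_0$.

3. Suppose $d=0$. The vectors $b\cdot\ell$ are primitive in a lattice of covolume 1, and $\tau^{-1/2}\ll|b\cdot\ell|\ll T^{1/2}$. Such a lattice has $O(1+z^2)$ primitive vectors of length at most $z$. Hence $\sum|b\cdot\ell|^{-1}\ll\tau^{1/2}+T^{1/2}$.

Altogether,
$$\frac{\mathbb P(\mu^*\le T)}{T}\ll W_0^\epsilon\Bigl(\frac{T^2+T\tau}{W_0}+\frac{1+(\tau/T)^{1/2}}{W_0^{1/2}}\Bigr).$$
Summing over dyadic $T$ with $1/\tau\ll T\ll W_0^{1/3}$ gives $O(\tau W_0^{-1/3+\epsilon})$. The event $\mu^*>W_0^{1/3}$ adds at most $W_0^{-1/3}$ to the expectation. This proves (5). ∎

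**Proof of Theorem 3.1.** By (3) and Lemmas 3.2 and 3.3,
$$\mathcal N\ll W^\epsilon\,\frac{R^5\eta}{q}\Bigl(1+\frac{W^{2/3}\log2R}{R}\Bigr).$$
If $W\le R$, the last factor is bounded. If $R<W\le R^{3/2}$, it is $O(\log 2W)$. ∎

## 4. Uniformity estimates

In this section $1\le Q\le4X^{1/3}$ and $Y=QX$, so that $Q\ll Y^{1/4}$. Let $\mathcal T_\Sigma$ be the set of curves of type $\Sigma$ in $\mathcal T(X,Q)$, and put $\eta=\min\{1,m/Q\}$. If $\mathcal T_\Sigma$ is nonempty, then (1) gives
$$m\ll Q,\qquad q/\eta\ll Q^2,\qquad|\Delta|\ll\eta Y\ \text{ on }\mathcal T_\Sigma.\tag{9}$$

We aim for a bound $O(Q^\epsilon Y^{5/6}\eta/q)$ for each type. This suffices, because
$$\sum_\Sigma\frac{Y^{5/6}\eta}{q}\le\frac{Y^{5/6}}{Q}\sum_{m\ll Q}\frac{3^{\omega(m)}}{\mathrm{rad}(m)}\ll X^{5/6}Q^{-1/6+\epsilon}.\tag{10}$$
The last step uses the convergence of $\sum_m3^{\omega(m)}m^{-\epsilon}/\mathrm{rad}(m)$, which is clear from its Euler product.

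**Lemma 4.1.** *We have $\#\mathcal T_\Sigma\ll Q^\epsilon Y^{5/6}\eta/q$.*

**Proof.** Put $q_1=\prod_{p\in\Sigma}p^\alpha$. By Lemma 2.1(b), $A$ is divisible by $q/q_1$. Since $q/q_1\le m\ll Y^{1/4}$, there are $O(Y^{1/3}q_1/q)$ choices for $A$.

Given $A$, the conditions $H\asymp Y$ and $|\Delta|\ll\eta Y$ confine $B$ to two intervals of length $O(\eta Y^{1/2})$. Also $B$ lies in $O(Q^\epsilon)$ classes modulo $q_1$. By (9) we have $q_1\le q\ll\eta Y^{1/2}$. So there are $O(Q^\epsilon\eta Y^{1/2}/q_1)$ choices for $B$. ∎

### 4.1. Locally trivial Selmer elements

For $n=2,3,4,5$, let $(G,V)$ be the space of genus one models of degree $n$ used in [1, 2, 3, 4] respectively. The group $G$ is semisimple, and $\dim V=\dim G+2$. After a fixed rescaling, we regard the two invariants of $V$ as $A$ and $B$. We use the following facts from those papers, and from [8] for the section $s$.

- For a field $K\supset\mathbb Q$, the soluble $G(K)$-orbits with invariants $(A,B)$ correspond to the elements of $E_{AB}(K)/nE_{AB}(K)$. The locally soluble $G(\mathbb Q)$-orbits correspond to $\mathrm{Sel}_n(E_{AB})$, compatibly with localization.
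- There is a polynomial map $s:\mathbb A^2\to V$ such that $s(A,B)$ represents the identity. For $n=2$, we have $s(A,B)=4y(x^3+Axy^2+By^3)$.
- The rescaling can be chosen so that $s$ has integral coefficients and every Selmer element has a representative in $V(\mathbb Z)$.
- The group $G$ has class number one.

For $E\in\mathcal T_\Sigma$, let $S_n(E)$ be the kernel of
$$\mathrm{Sel}_n(E)\longrightarrow\prod_{v\in\Sigma\cup\{\infty\}}E(\mathbb Q_v)/nE(\mathbb Q_v).$$
Each factor has at most $n^3$ elements, so
$$|\mathrm{Sel}_n(E)|\ll Q^\epsilon|S_n(E)|.\tag{11}$$

**Lemma 4.2.** *Every element of $S_n(E_{AB})$ has a representative $v\in V(\mathbb Z)$ that lies in $G(\mathbb R)\cdot s(A,B)$, and in $G(\mathbb Z_p)\cdot s(A,B)$ for every $p\in\Sigma$.*

**Proof.** Start with any integral representative $v'$. For $p\in\Sigma$, choose $g_p\in G(\mathbb Q_p)$ with $g_pv'=s(A,B)$. For other $p$, put $g_p=1$. By class number one, there is $\gamma\in G(\mathbb Q)$ lying in $G(\mathbb Z_p)g_p$ for all $p$. Take $v=\gamma v'$. The real condition holds for every representative. ∎

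### 4.2. Proof of Theorem 1.4 for $n=2$

There are $O(Y^{1/2})$ curves of height at most $2Y$ with a rational point of order 2. Descent by 2-isogeny gives $|\mathrm{Sel}_2(E)|\ll Y^\epsilon$ for each of them. Since $Y\ll X^{4/3}$, their total contribution is $O(XY^{-1/6})=O(X^{5/6}Q^{-1/6})$.

Now let $E\in\mathcal T_\Sigma$ have no such point. Let $f$ be the representative of a nontrivial element of $S_2(E)$ given by Lemma 4.2. We check that $f$ is counted by Theorem 3.1.

First, $f$ has no rational root and its cubic resolvent is irreducible. So $f$ is generic.

Second, for each $p\in\Sigma$, Lemma 2.1(a) shows that the $\mathrm{PGL}_2(\mathbb Z_p)$-orbit of $f$ meets $L\otimes\mathbb Z_p$. This lattice is stable under diagonal matrices and unit scalars, so the $\mathrm{SL}_2(\mathbb Z_p)$-orbit meets it too. By strong approximation, the $\mathrm{SL}_2(\mathbb Z)$-orbit of $f$ meets $L$.

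Third, consider the real orbit. If $\eta$ is below a small absolute constant, then $|A|\asymp Y^{1/3}$, and we take $x_0=-3B/(2A)$. Otherwise we take $x_0=0$. By (2) and (9), translating $s(A,B)$ by $x_0$ gives a form with
$$a_0\ll\eta Y^{1/2},\quad a_1\ll\eta Y^{1/3},\quad a_2\ll Y^{1/6},\quad a_3=4,\quad a_4=0.$$
A diagonal matrix multiplies $a_i$ by $Y^{(i-2)/6}$, and so produces a form of norm $O(Y^{1/6})$. The norm is unchanged by $x\mapsto-x$. Hence the $\mathrm{SL}_2(\mathbb R)$-orbit of $f$ contains a form of norm $O(Y^{1/6})$.

Finally, Lemma 2.2 and (9) give $W\le m\eta^{-1/2}\ll Q\ll Y^{1/4}$. So Theorem 3.1 applies with $R$ a large constant multiple of $Y^{1/6}$. Distinct pairs consisting of a curve and a Selmer element give distinct orbits. Hence the nontrivial elements of the groups $S_2(E)$ number $O(Q^\epsilon Y^{5/6}\eta/q)$ in total. Lemma 4.1 gives the same bound for the trivial elements. The result follows from (11) and (10). ∎

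### 4.3. Proof of Theorem 1.4 for $n=3,4,5$

Following [2, 3, 4], call a Selmer element *strongly irreducible* if it is nontrivial (for $n=3,5$), or if its image in $\mathrm{Sel}_2(E)$ is nontrivial (for $n=4$). For $n=4$ there are at most $|\mathrm{Sel}_2(E)|$ other elements. By (11), Lemma 4.1 and §4.2, it suffices to count the strongly irreducible elements of $S_n(E)$.

Put $D=\dim V$ and $\lambda=Y^{5/(6D)}$. Scaling $V$ by $\lambda$ multiplies $A$ by $Y^{1/3}$ and $B$ by $Y^{1/2}$.

Let $\mathfrak S$ be the usual Siegel set for $G(\mathbb Z)\backslash G(\mathbb R)$. Each $g\in\mathfrak S$ has the form $a\omega$, with $a$ in the diagonal torus and $\omega$ in a fixed compact set. The weights $\chi_i$ of the coordinates of $V$ have product 1. One coordinate $v_0$ has minimal weight $\chi_0$, in the sense that $\chi_i(a)\gg\chi_0(a)$ on $\mathfrak S$.

The cusp estimates of [2, 3, 4] give a constant $\delta>0$ such that, for any fixed ball $\mathcal B\subset V(\mathbb R)$,
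$$\int_{\mathfrak S}\#\{v\in V(\mathbb Z)\cap\lambda g\mathcal B:\ v\text{ strongly irreducible},\ v_0=0\}\,dg\ll\lambda^{D-\delta}.\tag{12}$$
The Haar density on $\mathfrak S$ decays like a power of each simple root. After decreasing $\delta$, we therefore also have
$$\mathrm{Vol}\{g\in\mathfrak S:\chi_0(a)\le z\}\ll z^\delta.\tag{13}$$

We now locate the representatives given by Lemma 4.2.

Let $p\in\Sigma$. By Lemma 2.1(b), the pair $(A,B)$ occupies $O(p^{2\alpha-j-1})$ classes modulo $p^\alpha$. The group $G(\mathbb Z/p^\alpha)$ has $O(p^{\alpha(D-2)})$ elements. So the representatives lie in a $G(\mathbb Z)$-stable set $\Omega$ of classes modulo $q_1=\prod p^\alpha$, of density $O(Q^\epsilon/q)$.

At the real place, let $\mathcal D$ be the set of real pairs with $1\le H\le2$ and $|\Delta|\ll\eta$. It is covered by $O(\eta^{-1})$ squares of side $\eta$. Fix a compact neighbourhood $G_0$ of the identity in $G(\mathbb R)$. Then $\mathcal R=G_0\cdot s(\mathcal D)$ lies in a fixed ball, and it is covered by $O(\eta^{1-D})$ cubes of side $\eta$. Scaling preserves the property of representing the identity, so our representatives lie in $G(\mathbb R)\cdot\lambda s(\mathcal D)$.

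Stabilizers have bounded order. Unfolding thus bounds the number of elements to be counted by a constant times
$$\int_{\mathfrak S}\#\{v\in V(\mathbb Z)\cap\lambda g\mathcal R:\ v\text{ strongly irreducible},\ v\bmod q_1\in\Omega\}\,dg.$$

Suppose first that $\lambda\eta\chi_0(a)\ge q_1$. Then $\lambda g\mathcal R$ is covered by $O(\eta^{1-D})$ boxes of volume $O((\lambda\eta)^D)$, with all sides $\gg q_1$. So the integrand is $O(Q^\epsilon Y^{5/6}\eta/q)$, as required.

On the rest of $\mathfrak S$ we have $\lambda\chi_0(a)\ll Q^2$, by (9). Points with $v_0=0$ are handled by (12). If there is a point with $v_0\ne0$, then $\lambda\chi_i(a)\gg1$ for every $i$, and the integrand is $O(\lambda^D)$. By (13), this part of $\mathfrak S$ contributes
$$\ll Y^{5/6}(Q^2/\lambda)^{\delta}.$$
If $\theta_n\le1/3$ is small enough and $Q\le4X^{\theta_n}$, this is $\ll Y^{5/6}Q^{-2}\ll Y^{5/6}\eta/q$. The theorem follows from (10). ∎

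## 5. Averages over families ordered by conductor

Let $\Phi$ be a nonempty set of elliptic curves defined by finitely many congruence conditions on $(A,B)$. Theorems 1.1 and 1.2 are special cases of the following result.

**Theorem 5.1.** *There is a constant $c_\Phi>0$ such that, for $n\in\{2,3,4,5\}$ and $1<\kappa\le1+\theta_n$,*
$$\#\{E\in\Phi\cap\mathcal F_\kappa:C(E)\le X\}\sim c_\Phi X^{5/6},\qquad\sum_{\substack{E\in\Phi\cap\mathcal F_\kappa\\C(E)\le X}}|\mathrm{Sel}_n(E)|\sim\sigma(n)\,c_\Phi X^{5/6}.$$

We use the theorems of Bhargava and Shankar in the following form. Let $\Psi$ be a family defined by an open and closed condition on $(A,B)$ at each prime. Suppose that for all large $p$ this condition admits every pair with $p^2\nmid\Delta$. Let $\nu(\Psi)$ be the product of the local densities, and let $\mathcal D\subset\mathbb R^2$ be bounded and semialgebraic. Then for $1\le n\le5$,
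$$\sum_{\substack{E_{AB}\in\Psi\\(AX^{-1/3},\,BX^{-1/2})\in\mathcal D}}|\mathrm{Sel}_n(E_{AB})|=\sigma(n)\,\nu(\Psi)\,\mathrm{Area}(\mathcal D)\,X^{5/6}+o(X^{5/6}).\tag{14}$$

In [1, 2, 3, 4] this is stated for $\mathcal D=\{H<1\}$. For general $\mathcal D$, one restricts the real fundamental sets to the part lying over $\mathcal D$, as in [10, §7.3]. The cusp, reducibility and tail counts can only decrease. Davenport's lemma still applies, and the Jacobian formula makes the main term proportional to the area.

**Proof of Theorem 5.1.** The number $i(E)=16|\Delta|/C(E)$ is a positive integer. Let $\Phi_i$ be the set of $E\in\Phi$ with $i(E)=i$. The conductor exponent is bounded, and it is locally constant where $\Delta\neq 0$. So $\Phi_i$ is a family to which (14) applies.

Fix $K\ge2$, and consider first the curves with $H(E)\le KC(E)$. They have $i(E)\le32K$, and all but finitely many of them lie in $\mathcal F_\kappa$. For $E\in\Phi_i$, the conditions $C(E)\le X$ and $H(E)\le KC(E)$ say that $(AX^{-1/3},BX^{-1/2})$ lies in the bounded semialgebraic set
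$$\mathcal D_{i,K}=\{0<16|\Delta|\le i,\ \ iH\le16K|\Delta|\}.$$
Put $c_K=\sum_{i\le32K}\nu(\Phi_i)\mathrm{Area}(\mathcal D_{i,K})$. By (14), there are $(c_K+o(1))X^{5/6}$ such curves, and their $n$-Selmer groups have total size $(\sigma(n)c_K+o(1))X^{5/6}$.

The remaining curves of $\mathcal F_\kappa$ with $C(E)\le X$ lie in sets $\mathcal T(X',Q)$. Here $X'=2^{-a}X$ with $a\ge1$, and $Q$ runs over the powers of 2 with $K/2\le Q\le4(X')^{\theta_n}$. Theorem 1.4 gives
$$\sum_{\substack{E\in\mathcal F_\kappa,\ C(E)\le X\\H(E)>KC(E)}}|\mathrm{Sel}_n(E)|\ll K^{-1/7}X^{5/6}.\tag{15}$$

The constants $c_K$ increase with $K$, and (15) shows that they are bounded. Letting $X\to\infty$ and then $K\to\infty$ proves both asymptotics, with
$$c_\Phi=\lim_{K\to\infty}c_K=\mathrm{Area}\{|\Delta|\le1\}\sum_{i\ge1}(i/16)^{5/6}\nu(\Phi_i).$$
Any nonempty $\Phi_i$ has positive density, so $c_\Phi>0$. ∎

The same proof applies to the family $\mathcal E_\kappa$ of [10] when $n=2$ and $1<\kappa<4/3$. Take $\Phi$ to be the curves with good reduction at 2 and 3. Up to finitely many curves, $\mathcal E_\kappa$ lies in $\Phi\cap\mathcal F_{4/3}$, and for each $K$ it contains all $E\in\Phi$ with $H(E)\le KC(E)$.

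**Proof of Corollary 1.3.** Let $r$ be the rank of $E$. Since $r\le|\mathrm{Sel}_2(E)|$, estimate (15) shows that the curves with $H>KC$ contribute $O(K^{-1/7})$ to the average rank. For the other curves we use the inequality
$$20r-15\le5^r\le|\mathrm{Sel}_5(E)|$$
of [4], together with (14) for $n=5$. This bounds their average rank by $(6+15)/20+o(1)$. Letting $K\to\infty$ gives $1.05$. ∎
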